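\documentclass[twoside]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}

\title{Chern classes of Hodge bundles and the arithmeticity of fake projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a compact quotient of the complex $n$-ball with the Betti numbers
of $\PP^{n}$ is arithmetic, for every $n$. For $n=2$ this is a theorem of
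Klingler and Yeung. By the work of Prasad and Yeung on the arithmetic case, it
follows that such fake projective spaces exist only for $n=2$ and $n=4$, and
that no ball quotient has the integral homology of $\PP^{n}$. So no hypothesis
on the fundamental group is needed in the Hirzebruch--Kodaira--Yau
characterization of $\PP^{n}$ by its cohomology ring and Pontryagin classes.
For $n\leq 6$ the integral cohomology ring alone characterizes $\PP^{n}$ among
compact K\"ahler manifolds. The proof determines the Chern classes of the Hodge
bundles attached to the Galois conjugates of the uniformizing representation.
\end{abstract}

\section*{Introduction}

By a \emph{ball quotient} we mean a compact complex manifold
$X=\Gamma\backslash\B$, where $\B$ is the unit ball in $\C^{n}$ and
$\Gamma\subset PU(1,n)$ is a torsion-free lattice. If $X$ has the Betti numbers
of $\PP^{n}$, it is a \emph{fake projective space} covered by the ball. Prasad
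and Yeung \cite{PY2} showed that this can happen only for $n=2$ and $n=4$,
\emph{provided that $\Gamma$ is arithmetic}. Their method, the volume formula
for arithmetic groups, says nothing about other lattices. Since $PU(1,n)$ has
real rank one, Margulis' arithmeticity theorem does not apply either.

We show that the proviso is always satisfied. More generally, let $X$ be a ball
quotient of even dimension $n$ with the following two properties:
\begin{itemize}
\item Every rational Hodge class on $X$ is a multiple of a power of
$c_{1}(X)$.
\item The topological Euler characteristic $e(X)$ is not divisible by $w^{n}$
for any integer $w\geq 2$.
\end{itemize}
Then $\Gamma$ is arithmetic (Theorem \ref{thm:main}). A fake projective space
covered by the ball has even dimension and both properties, because
$e(X)=n+1<2^{n}$.\\

The proof runs as follows. Each Galois conjugate of the standard representation
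underlies a variation of Hodge structure $V$ of rank $n+1$, and one has to show
that the new ones are unitary. If $V$ is not unitary, the smallest step $E$ of
its Hodge filtration is a nef proper subbundle. The Chern polynomials of $E$ and
$V/E$ then give a factorization
\[ c_{t}(E)\cdot c_{t}(V/E)=1+q\,t^{n+1}\quad\text{in }\Q[t]\:. \]
Positivity forces one of the factors to be linear. So the period domain of $V$
is again an $n$-ball, and the period map has a rational `degree'
$m\in\,]0,1]$ with $m^{n}e(X)\in\Z$. The second property gives $m=1$, and then
$V$ is the uniformizing variation or its dual, up to a twist of rank one.\\

For fake projective planes, the first of which is due to Mumford \cite{Mu},
arithmeticity was proved by Klingler \cite{Kl} and Yeung \cite{Ye}. The plan of
treating the Galois conjugates by Simpson's theory \cite{Si} and by the
integrality of characteristic numbers is theirs. In dimension two the only
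indefinite signatures are $(1,2)$ and $(2,1)$. In dimension $n$ all signatures
$(a,n+1-a)$ have to be considered, and excluding them is the main point of this
paper. The factorization argument we use for it is adapted from Tango \cite{Ta},
who applied it to morphisms from $\PP^{n}$ to Grassmannians. The finite places
are handled by the integrality theorem of Esnault and Groechenig \cite{EG}, as
in the work of Baldi--Ullmo \cite{BU} and Bader--Fisher--Miller--Stover
\cite{BFMS}. We know of no earlier proof of arithmeticity for $n>2$.\\

Our theorem closes the following gaps in the literature:
\begin{itemize}
\item \cite{PY2}: the restriction $n\in\{2,4\}$ now holds for all fake
projective spaces covered by the ball.
\item \cite{HK,Ya,Li}: a compact K\"ahler manifold with the integral cohomology
ring and the Pontryagin classes of $\PP^{n}$ was known to be $\PP^{n}$ if $n$ is
odd or if its fundamental group is finite. This now holds with no such
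condition.
\item \cite[Theorem 2]{De}: for $n\leq 6$ the integral cohomology ring was known
to characterize $\PP^{n}$, except possibly for ball quotients of dimension $4$
and $6$. These are still listed as possible exceptions in \cite{LXX}. They do
not exist.
\end{itemize}
We do not decide whether every K\"ahler manifold of even dimension $n$ with the
Betti numbers of $\PP^{n}$ is either $\PP^{n}$ or a ball quotient.

\tableofcontents

\section{The Hirzebruch proportionality theorem}

We begin with notation and with the classical results which are our starting
point. Put $N=n+1$. Fix a Hermitian form of signature $(1,n)$ on $\C^{N}$, and
identify $\B\subset\PP^{n}$ with the set of positive lines. For a ball quotient
$X=\Gamma\backslash\B$ put
\[ x:=\tfrac{1}{N}\,c_{1}(K_{X})\in H^{2}(X,\Q)\:. \]
This is an ample class.

Let $\widetilde\Gamma\subset SU(1,n)$ be the preimage of $\Gamma$, and let
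$\rho:\widetilde\Gamma\to SL_{N}(\C)$ be the inclusion. By Selberg's lemma we
can fix a torsion-free normal subgroup $\Lambda\subset\widetilde\Gamma$ of finite
index. It meets the centre trivially, so that
\[ \pi: Y:=\Lambda\backslash\B\longrightarrow X \]
is a finite \'etale Galois covering with $\pi_{1}(Y)=\Lambda$. We use $\pi^{*}$
to identify $H^{*}(X,\Q)$, as a Hodge structure, with the part of $H^{*}(Y,\Q)$
invariant under $\widetilde\Gamma$.

A flat bundle $V$ of rank $N$ on $Y$ has $c(V)=1$ in rational cohomology. If
$E\subset V$ is a line subbundle, the exact sequence
\[ 0\to{\cal O}_{Y}\to\Hom(E,V)\to\Hom(E,V/E)\to 0 \]
therefore gives
\begin{equation}\label{eq:euler}
c\bigl(\Hom(E,V/E)\bigr)=\bigl(1-c_{1}(E)\bigr)^{N}\in H^{*}(Y,\Q)\:.
\end{equation}
Take for $V$ the flat bundle defined by $\rho$, and for $E$ the tautological
line bundle. Then $\Hom(E,V/E)=TY$, and we obtain Hirzebruch's proportionality
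theorem \cite{Hi} in the form
\begin{equation}\label{eq:HP}
c(TX)=(1-x)^{N}\:,\qquad e(X)=(-1)^{n}N\int_{X}x^{n}\:. \tag{HP}
\end{equation}
In particular $e(X)$ has the sign $(-1)^{n}$. A ball quotient with the Betti
numbers of $\PP^{n}$ has $e(X)=n+1>0$, so its dimension is even. About the
arithmetic ones the following is known.

\begin{thm}[Prasad--Yeung \cite{PY1,PY2}]\label{thm:PY}
Let $X=\Gamma\backslash\B$ be a ball quotient with the Betti numbers of
$\PP^{n}$, and assume that $\Gamma$ is arithmetic. Then $n\in\{2,4\}$ and
$H_{1}(X,\Z)\neq 0$. Examples exist in both dimensions.
\end{thm}

\section{Arithmeticity of fake projective spaces}

We consider the following condition on a ball quotient $X$:
\begin{equation}\label{eq:H}
H^{2k}(X,\Q)\cap H^{k,k}(X)=\Q\cdot x^{k}\quad\text{for }0\leq k\leq n\:.
\tag{Hdg}
\end{equation}
It holds if all even Betti numbers $b_{0},\dots,b_{2n}$ are equal to one.

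\begin{thm}\label{thm:main}
Let $X=\Gamma\backslash\B$ be a ball quotient of even dimension $n\geq 2$
satisfying \eqref{eq:H}. If $e(X)$ is not divisible by $w^{n}$ for any integer
$w\geq 2$, then $\Gamma$ is arithmetic.
\end{thm}

The proof occupies Sections \ref{sec:galois} and \ref{sec:hodge}. We first draw
the consequences.

\begin{cor}\label{cor:fake}
Let $X=\Gamma\backslash\B$ be a ball quotient of dimension $n\geq 1$ with the
Betti numbers of $\PP^{n}$.
\begin{enumerate}
\item The lattice $\Gamma$ is arithmetic.
\item One has $n=2$ or $n=4$.
\item One has $H_{1}(X,\Z)\neq 0$.
\end{enumerate}
In particular no ball quotient has the integral homology of a projective space.
\end{cor}

\begin{proof}
By \eqref{eq:HP} the dimension is even. Condition \eqref{eq:H} holds, and
$0<e(X)=n+1<2^{n}$. So Theorem \ref{thm:main} gives the first claim. The other
two follow from Theorem \ref{thm:PY}.
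\end{proof}

\begin{cor}\label{cor:Pn}
Let $X$ be a compact K\"ahler manifold of dimension $n$ with
$H^{*}(X,\Z)=\Z[g]/(g^{n+1})$, where $g$ has degree two. Then $X$ is
biholomorphic to $\PP^{n}$ in each of the following cases:
\begin{enumerate}
\item The total Pontryagin class of $X$ is $(1+g^{2})^{n+1}$.
\item One has $n\leq 6$.
\end{enumerate}
\end{cor}

\begin{proof}
Since $H_{1}(X,\Z)=0$, Corollary \ref{cor:fake} shows that $X$ is not a ball
quotient.
\begin{enumerate}
\item What remains is the argument of Hirzebruch--Kodaira \cite{HK} and Yau
\cite{Ya}, see also \cite{Li}. We repeat it for convenience. The manifold $X$ is
projective with $\chi({\cal O}_{X})=1$. We may take $g$ ample, so that
$\int_{X}g^{n}=1$. Wu's formula and $Sq^{2}g^{n-1}=(n-1)g^{n}$ give
$c_{1}(X)=(N+2s)g$ with $s\in\Z$. The Todd class depends only on $c_{1}$ and the
Pontryagin classes, so
\[ 1=\chi({\cal O}_{X})=\int_{X}e^{sg}\Bigl(\frac{g}{1-e^{-g}}\Bigr)^{N}
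=\frac{(s+1)(s+2)\cdots(s+n)}{n!}\:. \]
Hence $s=0$ or $s=-N$. If $s=0$, then $X\simeq\PP^{n}$ by Kobayashi--Ochiai
\cite{KO}. If $s=-N$, then $c_{1}=-Ng$ and $K_{X}$ is ample. From
$c_{1}^{2}-2c_{2}=Ng^{2}$ we get $2Nc_{2}=nc_{1}^{2}$. By Yau's theorem $X$ is
then a ball quotient, which has been excluded.
\item Debarre \cite[Theorem 2]{De}, refining Libgober--Wood \cite{LW}, proves
that for $n\leq 6$ such a manifold is either $\PP^{n}$ or a ball quotient of
dimension $4$ or $6$. \qedhere
\end{enumerate}
\end{proof}

\begin{rem}
Lattices acting on an irreducible bounded symmetric domain other than a ball are
arithmetic by Margulis' theorem. So every smooth compact quotient of an
irreducible bounded symmetric domain which has the Betti numbers of the compact
dual is arithmetic.
\end{rem}

\begin{rem}
Condition \eqref{eq:H} restricts neither the odd cohomology nor the
transcendental part of the even cohomology. For $n=2$ it says that $X$ has Picard
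number one. Rogawski conjectured that such a surface is arithmetic if $b_{1}=0$,
see \cite{Kl}. Theorem \ref{thm:main} gives this only when $e(X)$ is squarefree,
and we make no claim in the other cases.
\end{rem}

\section{Galois conjugates of the uniformizing representation}\label{sec:galois}

Theorem \ref{thm:main} comes from a more precise statement about each Galois
conjugate, in which the Euler characteristic plays no role. For a field
automorphism $\sigma$ of $\C$, let
$\rho^{\sigma}:\widetilde\Gamma\to SL_{N}(\C)$ be obtained from $\rho$ by
applying $\sigma$ to the matrix entries. The centre of $SU(1,n)$ acts by scalars
under $\rho^{\sigma}$ and under its dual. So both define actions of $\Gamma$ on
$\PP^{n}$.

\begin{thm}\label{thm:conj}
Let $X$ be a ball quotient of even dimension $n\geq 2$ satisfying \eqref{eq:H}.
Assume that $\rho^{\sigma}(\Lambda)$ preserves no definite Hermitian form. Then
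for $\rho'$ equal to $\rho^{\sigma}$ or to its dual the following holds.
\begin{enumerate}
\item The group $\rho'(\Lambda)$ preserves a Hermitian form of signature
$(1,n)$. Let $\B'\subset\PP^{n}$ be its ball of positive lines.
\item There is a holomorphic map $f:\B\to\PP^{n}$ with image in $\B'$, which is
$\Gamma$-equivariant with respect to $\rho'$ and has rank $n$ at some point.
\item The holomorphic vector bundle $H:=\Gamma\backslash f^{*}T\PP^{n}$ on $X$
satisfies
\[ c(H)=(1-mx)^{N}\in H^{*}(X,\Q) \]
for some rational number $m>0$.
\end{enumerate}
\end{thm}

We prove this in the next section. For $\gamma\in\Lambda$ write
\[ t(\gamma):=\tr\Ad\rho(\gamma)=\tr\rho(\gamma)\cdot\tr\rho(\gamma)^{-1}-1\:, \]
and let $k\subset\C$ be the field generated by these numbers. Note that
$\tr\Ad$ is a class function on $PGL_{N}(\C)$, and that it does not change when
a representation is replaced by its dual.

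\begin{cor}\label{cor:m}
In the situation of Theorem \ref{thm:conj} one has:
\begin{enumerate}
\item $m^{n}\cdot e(X)\in\Z$.
\item $m\leq 1$.
\item If $m=1$, then $\sigma$ is the identity on $k$.
\end{enumerate}
\end{cor}

\begin{proof}
\begin{enumerate}
\item The bundle $H$ lives on $X$ itself, so its Chern numbers on $X$ are
integers. Since $n$ is even, \eqref{eq:HP} gives
\[ \int_{X}c_{n}(H)=Nm^{n}\int_{X}x^{n}=m^{n}\cdot e(X)\:. \]
\item The differential of $f$ descends to a map $df:TX\to H$, whose determinant
is not identically zero. Its divisor of zeros $R$ is effective or zero, with
class
\[ [R]=c_{1}(H)-c_{1}(TX)=N(1-m)\,x\:. \]
Intersecting with $x^{n-1}$ we find $m\leq 1$, with equality only if $R=0$.
\item If $m=1$, then $f:\B\to\B'$ is a local biholomorphism. The pullback of the
Bergman metric of $\B'$ descends to the compact manifold $Y$, so it is complete.
Hence $f$ is a covering map, and it is biholomorphic because $\B'$ is simply
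connected. A biholomorphism between two balls in $\PP^{n}$ is the restriction of
an element of $PGL_{N}(\C)$. By equivariance this element conjugates the
projective representations $\rho$ and $\rho'$. Thus
\[ \sigma\bigl(t(\gamma)\bigr)=\tr\Ad\rho'(\gamma)=t(\gamma)
\quad\text{for all }\gamma\in\Lambda\:. \qedhere \]
\end{enumerate}
\end{proof}

To deduce Theorem \ref{thm:main} we need three known results, valid for every
ball quotient of dimension $n\geq 2$.

\begin{enumerate}
\item[L1:] The representation $\rho|_{\Lambda}$ is irreducible by Borel's density
theorem, and $H^{1}(\Lambda,\mathfrak{sl}_{N}(\C))=0$ for the adjoint action by
Weil \cite{We}. Both properties are purely algebraic, so they pass to every
$\rho^{\sigma}|_{\Lambda}$.
\item[L2:] Let $Y$ be a projective manifold. An irreducible representation
$\pi_{1}(Y)\to SL_{N}(\C)$ with $H^{1}(\pi_{1}(Y),\mathfrak{sl}_{N}(\C))=0$ is
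conjugate to a representation over the ring of integers of a number field
\cite[Theorem 1.1]{EG}.
\item[L3:] The lattice $\Lambda$ is arithmetic if $k$ is a number field, all
$t(\gamma)$ are algebraic integers, and the set
$\{\tau(t(\gamma))\mid\gamma\in\Lambda\}$ is real and bounded for every embedding
$\tau:k\to\C$ other than the inclusion. This is the standard arithmeticity
criterion, see \cite[Lemma 4.1]{Mo} and \cite[\S 12.2]{DM}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (L1) and (L2), the field $k$ is a number field and all $t(\gamma)$ are
algebraic integers. Let $\tau:k\to\C$ be an embedding other than the inclusion,
and extend it to an automorphism $\sigma$ of $\C$.

Suppose that $\rho^{\sigma}(\Lambda)$ preserves no definite Hermitian form. By
Corollary \ref{cor:m} we get a rational number $m$ with $0<m<1$ and
$m^{n}e(X)\in\Z$. Write $m=u/w$ in lowest terms. Then $w\geq 2$ and $w^{n}$
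divides $e(X)$, contrary to the hypothesis.

So $\rho^{\sigma}(\Lambda)$ is unitary. The numbers
$\tau(t(\gamma))=|\tr\rho^{\sigma}(\gamma)|^{2}-1$ are therefore real and
bounded. By (L3) the lattice $\Lambda$ is arithmetic. Its image has finite index
in $\Gamma$, so $\Gamma$ is arithmetic as well.
\end{proof}

\section{Hodge theoretic construction of the equivariant maps}\label{sec:hodge}

The map $f$ of Theorem \ref{thm:conj} will be a period map. Let $(V,\nabla)$ be
a flat bundle on a connected projective manifold $Y$ of dimension $n$. A
\emph{polarized complex variation of Hodge structure} on $V$ consists of a flat
Hermitian form $\psi$ and a finite decreasing filtration $F$ by holomorphic
subbundles, such that:
\begin{itemize}
\item $\nabla F^{p}\subset F^{p-1}\otimes\Omega^{1}_{Y}$.
\item The form $\psi$ is non-degenerate on each $F^{p}$, and $(-1)^{p}\psi$ is
positive definite on the orthogonal complement of $F^{p+1}$ in $F^{p}$.
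\end{itemize}
These definite forms add up to the Hodge metric on $V$. The dual bundle
$V^{*}$ carries the dual variation, whose filtration consists of the annihilators
of the $F^{p}$. We write $E$ for the smallest non-zero step of $F$, and
\[ \theta:TY\to\Hom(E,V/E) \]
for the map induced by $\nabla$. We use the following facts.

\begin{enumerate}
\item[VHS1:] The flat bundle of an irreducible representation
$\pi_{1}(Y)\to SL_{N}(\C)$ with $H^{1}(\pi_{1}(Y),\mathfrak{sl}_{N}(\C))=0$
carries a polarized complex variation of Hodge structure \cite[Lemma 4.5]{Si}.
\item[VHS2:] On an irreducible flat bundle the filtration $F$ of such a variation
is unique up to a shift of the indices \cite[Proposition 1.13]{Del}. In
particular $E$ is unique.
\item[VHS3:] The curvature $\Theta$ of $E$ for the Hodge metric satisfies
$\langle\Theta(v,\bar v)s,s\rangle=|\theta(v)s|^{2}$, by Griffiths \cite{Gr}. So
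$E$ is nef, and $c_{1}(E)$ is represented by a semipositive form whose null space
at each point is the kernel of $\theta$.
\item[VHS4:] Let $E$ be a nef bundle and $x$ an ample class. Define the Segre
classes by $\sum_{j}s_{j}(E)=c(E^{*})^{-1}$. Then by \cite{FL,DPS} one has for
all $j$
\[ \int_{Y}c_{j}(E)\,x^{n-j}\geq 0\quad\text{and}\quad
\int_{Y}s_{j}(E)\,x^{n-j}\geq 0\:. \]
\end{enumerate}

The last ingredient is elementary. It is the form in which we need Tango's
argument \cite{Ta}.

\begin{lem}\label{lem:poly}
Let $N\geq 3$ be odd. Let $P,S\in\Q[t]$ be polynomials with non-negative
coefficients, with $P(0)=S(0)=1$ and $P'(0)>0$. Assume that
\[ P(t)\,S(-t)=1+q\,t^{N}\quad\text{for some }q\in\Q\:. \]
Then $\deg P+\deg S=N$, and one of $P$, $S$ has degree one.
\end{lem}

\begin{proof}
Since $P$ is not constant, we have $q\neq 0$ and $\deg P+\deg S=N$. The
coefficient of $t$ gives $S'(0)=P'(0)>0$. Replacing $t$ by $-t$ exchanges the
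roles of $P$ and $S$, and changes the sign of $q$. So we may assume $q>0$. Let
$m>0$ be the real $N$-th root of $q$, and let $\mu_{N}$ be the group of $N$-th
roots of unity. Then
\[ 1+q\,t^{N}=\prod_{\zeta\in\mu_{N}}(1+m\zeta t)\:, \]
and each of $P(t)$, $S(-t)$ is the product of some of these factors.

We claim that $m$ is rational. The non-zero rational number $P'(0)$ is $m$ times
a sum of roots of unity, so $m\in\Q(\mu_{N})$. This field is abelian over $\Q$.
Hence the real field $\Q(m)$ is Galois over $\Q$, and every conjugate of $m$ is a
real $N$-th root of $q$. As $N$ is odd, there is only one such root. This proves
the claim.

Put $\widetilde P(t)=P(t/m)$ and $\widetilde S(t)=S(t/m)$. Their coefficients are
non-negative rational numbers. They are also algebraic integers, being up to sign
elementary symmetric functions of roots of unity. So they are non-negative
integers. Setting $t=1$ in $\widetilde P(t)\,\widetilde S(-t)=1+t^{N}$, we see
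that $\widetilde P(1)$ divides $2$. But the coefficients of $1$ and of $t$ in
$\widetilde P$ are both at least one. Therefore $\widetilde P(t)=1+t$.
\end{proof}

\begin{ex}
The lemma fails for even $N$, as the identity
\[ (1+2t+2t^{2})(1-2t+2t^{2})=1+4t^{4} \]
shows. This is why Theorem \ref{thm:conj} is stated for even $n$. For fake
projective spaces covered by the ball it is no restriction, by \eqref{eq:HP}.
\end{ex}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
Let $\widetilde\Gamma$ act on $\B\times\C^{N}$ by
$\gamma(z,v)=(\gamma z,\rho^{\sigma}(\gamma)v)$, and let
$V=\Lambda\backslash(\B\times\C^{N})$ be the resulting flat bundle on $Y$. By
(L1) and (VHS1) it is irreducible and carries a polarized complex variation of
Hodge structure. We have $E\neq V$, since otherwise $\psi$ would be definite. So
the ranks $a$ of $E$ and $b$ of $V/E$ satisfy
\[ a+b=N\quad\text{and}\quad 1\leq a,b\leq n\:. \]

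\emph{Step 1: the Chern classes come from $X$.} Since $\Lambda$ is normal in
$\widetilde\Gamma$, every $\gamma\in\widetilde\Gamma$ induces an automorphism of
the flat bundle $V$, covering a holomorphic automorphism of $Y$. It carries our
variation to another polarized variation on $V$. By (VHS2) it preserves $E$.
Hence the Chern classes of $E$ and of $V/E$ are $\widetilde\Gamma$-invariant
Hodge classes. By \eqref{eq:H} there are unique polynomials $P,S\in\Q[t]$ with
constant term one, with $\deg P\leq a$ and $\deg S\leq b$, such that
\[ c(E)=P(x)\quad\text{and}\quad c(V/E)=S(-x)\:. \]

\emph{Step 2: the ranks.} From $c(V)=1$ and $x^{n}\neq 0$ we get
$P(t)S(-t)\equiv 1$ modulo $t^{N}$. This product has degree at most $a+b=N$, so
\[ P(t)\,S(-t)=1+q\,t^{N}\quad\text{with }q\in\Q\:. \]
Moreover $S(x)=c((V/E)^{*})=c(E^{*})^{-1}$. By (VHS3) and (VHS4), the
coefficients of $P$ and of $S$ are non-negative. The map $\theta$ is not
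identically zero, for otherwise $E$ would be a flat subbundle of the irreducible
flat bundle $V$. So (VHS3) gives $\int_{Y}c_{1}(E)\,x^{n-1}>0$, that is,
\[ m:=P'(0)>0\:. \]
By Lemma \ref{lem:poly} we have $\deg P=a$ and $\deg S=b$, and $a=1$ or $b=1$.

If $a=1$, put $\rho'=\rho^{\sigma}$. If $b=1$, the only steps of the filtration
are $0\subset E\subset V$. The smallest non-zero step of the dual variation is
then the line bundle $(V/E)^{*}$. It is $\widetilde\Gamma$-invariant and has
first Chern class $c_{1}(E)$. In this case let $\rho'$ be the dual of
$\rho^{\sigma}$, and replace $(V,E)$ by $(V^{*},(V/E)^{*})$. In both cases $E$ is
now a $\widetilde\Gamma$-invariant line bundle with $c_{1}(E)=mx$, where $m$ is
rational and positive.

\emph{Step 3: the period map.} We have
$\int_{Y}c_{1}(E)^{n}=m^{n}\int_{Y}x^{n}>0$. So the semipositive form in (VHS3)
is positive definite at some point, and $\theta$ is injective there. Let $p$ be
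the largest index with $F^{p}\neq 0$, so that $E=F^{p}$. The map $\theta$ takes
its values in $\Hom(E,F^{p-1}/E)$. Hence $F^{p-1}/E$ has rank at least $n$, which
means that $F^{p-1}=V$. Therefore the flat form $(-1)^{p}\psi$ has signature
$(1,n)$ and is positive on $E$. This proves the first assertion.

Pull $E$ back to a line subbundle of $\B\times\C^{N}$, and define
$f:\B\to\PP^{n}$ by $f(z)=E_{z}$. This map is holomorphic and takes its values in
$\B'$. It is equivariant because $E$ is $\widetilde\Gamma$-invariant. Under the
usual identification $f^{*}T\PP^{n}=\Hom(E,V/E)$ its differential is $\theta$, so
$f$ has rank $n$ at some point. This proves the second assertion.

Finally $\pi^{*}H=\Hom(E,V/E)$, so that \eqref{eq:euler} gives
$c(H)=(1-mx)^{N}$.
\end{proof}

\end{document}
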